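\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bL}{\mathbf{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
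\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Generic simplicity of resonances]{Hecke triangle groups, transfer operators and generic simplicity of resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-elementary, finitely generated Fuchsian group of infinite covolume. We prove that at a generic point of the Teichm\"uller space of $\Gamma$ every non-real zero of the Selberg zeta function is simple. The same holds for the real zeros, outside a discrete set of rational numbers that depends only on the topological type. There is no restriction on the genus or on the number of funnels, cusps and cone points. Thus a generic hyperbolic surface of infinite area has simple non-real resonances. For the Hecke triangle groups $\Gamma_w$ the conclusion holds for all but countably many $w>2$. The proof uses Harnack's inequality in a complexified length parameter to follow a resonance to the boundary of Teichm\"uller space, where the transfer operator is governed by a sequence of finite matrices attached to a graph.
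\end{abstract}
\maketitle

\section{Introduction}

For $w>2$ the maps $z\mapsto -1/z$ and $z\mapsto z+w$ generate the Hecke triangle group $\Gamma_w$, a Fuchsian group of infinite covolume. Soares \cite{So} expressed its Selberg zeta function through an infinite matrix built from values of the Riemann zeta function. He also proved that there is just one zero in $\re(s)>\frac12$, a simple zero at the Hausdorff dimension of the limit set. This paper is about the multiplicities of all the other zeros, for $\Gamma_w$ and for every other group of its kind.

Throughout, $\Gamma<\mathrm{PSL}_2(\RR)$ is a non-elementary, finitely generated Fuchsian group of infinite covolume. The quotient $X=\Gamma\backslash\HH^2$ has at least one funnel, and it may have cusps and cone points. Its Selberg zeta function is given for large $\re(s)$ by
$$
Z_X(s)=\prod_{[\gamma]}\prod_{k=0}^\infty\left(1-e^{-(s+k)\ell(\gamma)}\right),
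$$
where $[\gamma]$ runs over the primitive hyperbolic conjugacy classes and $\ell(\gamma)$ is the displacement length. It continues meromorphically to $\CC$, with poles in
$$
\cP=\tfrac12(1-\NN_0).
$$
When $X$ is smooth, Borthwick--Judge--Perry \cite{BJP} showed that the zeros of $Z_X$ outside $\cP$ are the resonances of the Laplacian, with the same multiplicities; see \cite{DP} for orbifolds. By Guillop\'e--Zworski \cite{GZ}, the number of resonances of such a surface in a disk of radius $R$ has exact order $R^2$.

Let $\cT$ be the Teichm\"uller space of $X$, in which the lengths of the funnels are allowed to vary. It is a connected real-analytic manifold of positive dimension. Put
$$
\cE=\cP\cup\{s\in\CC : Z_Y(s)=0 \text{ for all } Y\in\cT\}.
$$
Our main result is the following.

\begin{thm}\label{main}
Let $\cT$ be as above. Then
\begin{enumerate}
\item[(i)] $\cE$ is a discrete set of rational numbers, and
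\item[(ii)] there is a meagre set $\mathcal N\subset\cT$ of Lebesgue measure zero, countable if $\dim\cT=1$, such that for every $X\in\cT\smallsetminus\mathcal N$ all zeros of $Z_X$ outside $\cE$ are simple.
\end{enumerate}
In particular, for generic $X$ all non-real zeros of $Z_X$ are simple.
\end{thm}

\begin{remark}
For generic Riemannian metrics on a closed manifold the simplicity of eigenvalues is a theorem of Uhlenbeck \cite{Uh}. Generic simplicity of resonances was proved by Klopp--Zworski \cite{KZ} in Euclidean scattering and by Borthwick--Perry \cite{BP} for potential perturbations on asymptotically hyperbolic manifolds, the latter using Agmon's perturbation theory \cite{Ag}. These arguments split a multiple eigenvalue or resonance by a perturbation chosen from an infinite-dimensional space. In constant curvature there are only finitely many parameters, and for $\Gamma_w$ there is only one. To our knowledge, no non-elementary hyperbolic surface of infinite area was previously known to have only simple non-real resonances.
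\end{remark}

\begin{remark}
Some exceptions are unavoidable. For smooth $X$ the function $Z_X$ vanishes at $s=-k$ to order at least $(2k+1)|\chi(X)|$, see \cite{BJP}. Symmetries also force multiplicities, since $Z_X$ then factors into twisted zeta functions, some of which may be repeated \cite{BW,So}. We do not determine $\cE$ exactly, and the theorem does not decide whether a given surface lies in $\mathcal N$.
\end{remark}

The groups $\Gamma_w$, $w>2$, fill out a one-dimensional Teichm\"uller space. So do their torsion-free subgroups $\Gamma_w^1$ of index two, which uniformize the spheres with two cusps and one funnel. Hence:

\begin{cor}
For all but countably many $w>2$, every zero $s\notin\QQ$ of the Selberg zeta function of $\Gamma_w$ is simple. The same holds for $\Gamma_w^1$.
\end{cor}

Combining Theorem \ref{main} with \cite{BJP} gives the spectral form of the result.

\begin{cor}
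Let $\Gamma$ be torsion-free and $X\in\cT\smallsetminus\mathcal N$. Then every resonance of $X$ outside $\cE$ has multiplicity one. At such a resonance the resolvent $(\Delta_X-s(1-s))^{-1}$ has a simple pole with residue of rank one.
\end{cor}

Let us describe the proof. If the theorem fails, then $Z_X(s)$, as a function of $s$ and $X$ together, vanishes to second order along a hypersurface. We follow this hypersurface through a family of surfaces which look like a fixed graph with edges of length about $L\to\infty$. For a self-adjoint operator one would follow an analytic eigenvalue branch and estimate its derivative, as in Wolpert \cite{Wo}, Judge \cite{Ju} and Hillairet--Judge \cite{HJ}. No such estimate is available for resonances, which might run off to infinity. We proceed instead in three steps.
\begin{enumerate}
\item We let $L$ range over a half-plane. The numbers $sL$ then omit almost a half-plane, and Harnack's inequality gives points of the hypersurface with $|s|\le L^{1/10}$.
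\item In this range, the zeros near the line $\re(s)=-k$ are described by a polynomial attached to the graph. We prove a lower bound for its discriminant for every $k$. This yields a circle which multiple zeros cannot cross as $L$ increases.
\item A multiple zero $s$ that stays bounded would make both $s$ and $e^{-sL}$ Puiseux series in $e^{-L}$. This forces $s$ to be a rational constant.
\end{enumerate}

\begin{remark}
The resonances near $\re(s)=0$ of surfaces with long funnels have been described in terms of graphs by Weich \cite{We}, Pollicott--Vytnova \cite{PV} and Li--Matheus--Pan--Tao \cite{LMPT}. This corresponds to $k=0$ in the second step. Lemma \ref{graph} is in the spirit of Friedlander's theorem \cite{Fr} on simple eigenvalues of metric graphs. The use of plurisubharmonic functions to prove generic statements about resonances goes back to Christiansen \cite{Ch}.
\end{remark}

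\subsection*{Notation}
The letters $C,c$ denote positive constants whose values may change from line to line. They may depend on the topological type and on parameters that have been fixed, but never on $s$, $L$, $k$ or $R$. We write $[\xi^i]f$ for the $i$-th Taylor coefficient of $f$ at $0$, and $\DD$ for the unit disk.

\subsection*{Organization}
In Section \ref{sec2} we set up the transfer operator and the surfaces with long edges. In Section \ref{sec3} we analyse the determinant for long edges and construct the circle of the second step. Theorem \ref{main} is proved in Section \ref{sec4}.

\section{Selberg zeta function and transfer operators}\label{sec2}

\subsection{Potential theory}
We need two elementary facts.

\begin{lemma}\label{fibre}
Let $U$ be a connected complex manifold, let $D\subset\CC$ be open, and let $\cC\subset D\times U$ be an analytic hypersurface with discrete fibres $\cC_u$ over $U$. Let $\psi$ be pluriharmonic near $\cC$ and put $\psi_*(u)=\inf_{s\in\cC_u}\psi(s,u)$, with $\inf\emptyset=+\infty$. If $\cC\cap\{\psi\le M\}$ is proper over $U$, then $\min(M,\psi_*)$ is plurisuperharmonic. If this holds for all $M$, then $\psi_*$ is plurisuperharmonic or identically $+\infty$.
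\end{lemma}

\begin{proof}
By the Weierstrass preparation theorem, the relevant part of $\cC$ is locally a finite branched cover of $U$. So $\min(M,\psi_*)$ is continuous, and away from the branch locus it is locally a minimum of finitely many pluriharmonic functions. The last assertion follows by letting $M\to\infty$.
\end{proof}

\begin{lemma}\label{harnack}
Let $0<\beta<\pi/2$ and $L_*\in\RR$, and let $u\ge0$ be superharmonic on the sector $|\arg(L-L_*)|<\beta$. Then for $\Lambda\ge2\rho>0$,
$$
\min_{L_*+\Lambda\le L\le L_*+2\Lambda}u(L)\le C_\beta\,(\Lambda/\rho)^{\pi/2\beta}\,u(L_*+\rho).
$$
\end{lemma}

\begin{proof}
The map $L\mapsto((L-L_*)/\Lambda)^{\pi/2\beta}$ sends the sector to the right half-plane and the segment to a fixed segment $J$. By Hopf's lemma, the harmonic measure of $J$ in the slit half-plane, seen from $\zeta\in(0,\frac12]$, is at least $c\zeta$. Now apply the minimum principle.
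\end{proof}

\subsection{Spines and the transfer operator}\label{spines}
Suppose that $X$ has genus $g$, has $n_f$ funnels, and has $n_0$ cusps and cone points altogether. Then
$$
d=\dim\cT=6g-6+3n_f+2n_0 .
$$
Fill in the cusps and fix an embedded graph $G$ onto which the resulting surface retracts, such that each cusp and each cone point is a vertex of degree one and all other vertices have degree three. By Euler's formula $G$ has $d$ edges.

An edge ending at a cone point of order two is called \emph{folded}, and that endpoint is from now on not counted as a vertex. Since $\Gamma$ is non-elementary, at least one vertex remains. A \emph{port} is an end of an edge at a vertex. Let $\cA$ be the set of ports and $N=|\cA|$. For $a\in\cA$ let $\bar a$ be the other end of the same edge, with $\bar a=a$ on a folded edge.

The preimage of $G$ in $\HH^2$, together with the parabolic fixed points, is a tree whose vertices have degree at least three. The group $\Gamma$ acts freely on its directed edges, with one orbit for each port. The hyperbolic elements are exactly those that translate along a line of the tree.

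Each edge of the tree is dual to a geodesic which meets the boundary of the convex hull of the limit set orthogonally at two points. These geodesics have pairwise disjoint closures. For a directed edge $\vec e$, extend the dual geodesic to a circle in the Riemann sphere, and let $D_{\vec e}$ be the open disk it bounds on the side to which $\vec e$ points. If $\vec e\,'$ follows $\vec e$ without backtracking, then $\overline{D_{\vec e\,'}}\subset D_{\vec e}$.

Choose a directed edge $\vec e_a$ in the orbit of each port $a$, and a coordinate from $\mathrm{PSL}_2(\RR)$ in which $D_{\vec e_a}=\DD$. Every edge following $\vec e_a$ has the form $\gamma\vec e_{a'}$ for a unique pair $(\gamma,a')$, which we call a \emph{turn} from $a'$ to $a$. In our coordinates $\gamma$ maps $\overline\DD$ into $\DD$. On the direct sum of $N$ copies of the Bergman space of $\DD$ we define
$$
(\mathcal L_sf)_{a'}(\xi)=\sum_{a\in\cA}\ \sum_{\text{turns from $a'$ to $a$}}\gamma'(\xi)^s f_a(\gamma\xi).
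$$
Closed sequences of turns, up to cyclic permutation, correspond bijectively to hyperbolic conjugacy classes. The composition operator of such a sequence has trace $e^{-s\ell}/(1-e^{-\ell})$, where $\ell$ is the displacement length. The usual expansion of the logarithm of the determinant, as in \cite[Section~2.4]{So}, therefore gives
\begin{equation}\label{det}
Z_X(s)=\det(1-\mathcal L_s)
\end{equation}
for large $\re(s)$. The same identity holds with any other disks which the turns map compactly into one another.

\begin{lemma}\label{extension}
Every $X_0\in\cT$ has a connected neighbourhood $U$ in a complexification of $\cT$ such that $Z_X(s)$ extends to a meromorphic function on $\CC\times U$. Its poles lie in $\cP\times U$, and for some $s_*\notin\cP$ it has no zero on $\{s_*\}\times U$.
\end{lemma}

\begin{proof}
Keep the coordinates fixed and let the holonomy vary. There are finitely many turns, apart from one family
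$$
\gamma_n=g_1(1+n\mathsf N)g_2,\qquad n\ne0,
$$
for each cusp, where $\mathsf N$ is nilpotent. All these matrices depend real-analytically on $X$, and we complexify them. As $|n|\to\infty$, the maps $\gamma_n$ converge uniformly near $\overline\DD$ to a constant in $\DD$. So for $U$ small, all turns still map $\overline\DD$ into a fixed compact subset of $\DD$. We define $\gamma'(\xi)^s$ using the branch of $\log\gamma'$ which is real for real data.

It remains to continue the sum over $n$, which we do following Mayer \cite{Ma}. Dividing the matrix $\gamma_n$ by $n$, we see that for large $|n|$ the $n$-th summand has the form $|n|^{-2s}\Phi_s(1/n)$. Here $\Phi_s(u)$ is a family of trace-class operators, holomorphic near $u=0$ and entire in $s$. Its $j$-th Taylor coefficient in $u$ has rank at most $j+1$, because it involves only the $j$-jet of $f$ at one point. Expanding to order $J$, we obtain operators of finite rank multiplied by $\zeta(2s+j)$, $j<J$, plus a remainder holomorphic in $\re(s)>(1-J)/2$. Hence the determinant is meromorphic, with poles in $\cP\times U$. Finally, take $s_*$ real and large, and shrink $U$.
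\end{proof}

\subsection{Surfaces with long edges}\label{long}
To each vertex we attach M\"obius maps $h_m$. At a cusp, $h_m(\xi)=\xi+m$ with $m\in\mathbb Z\smallsetminus\{0\}$. At a cone point of order $q\geq 3$, and at a trivalent vertex with $q=3$, we take the rotations
$$
h_m(\xi)=\frac{\xi\cos\alpha_m+\sin\alpha_m}{-\xi\sin\alpha_m+\cos\alpha_m},\qquad \alpha_m=\frac{\pi m}{q},\quad 1\le m\le q-1 .
$$
Each port gets a coordinate $\xi$ on $\HH^2$ in which its vertex lies at $i$ (at $\infty$ for a cusp) and its edge runs down the imaginary axis. The three coordinates at a trivalent vertex differ by the maps $h_m$.

Let $\bL=(L_e)\in\RR^d$ have large entries and put $x_e=e^{-L_e}$. For each vertex, remove from $\HH^2$ the half-disk $|\xi|<\sqrt{x_e}$ of each of its ports. At a vertex of degree one, remove also the images of this half-disk under the $h_m$, and divide by the group they generate. Glue the pieces by $\xi\mapsto-x_e/\xi$. The removed half-disks have disjoint closures, so the result is a complete hyperbolic orbifold $X(\bL)\in\cT$. In it, $G$ has geodesic edges which meet at equal angles. The edge $e$ has length $L_e$, or $L_e/2$ if it is folded. In a cusp, length is measured from the horocycle of length one.

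\begin{lemma}\label{dominant}
The real-analytic map $\bL\mapsto X(\bL)$ is a local diffeomorphism outside a null set.
\end{lemma}

\begin{proof}
Since $d=\dim\cT$, it suffices to show that the map is injective. In a given marked surface, consider the total length of the geodesic realization of $G$ as a function of the positions in $\HH^2$ of the trivalent vertices. It is a sum of distance functions and Busemann functions, hence convex. A configuration with equal angles is a critical point. This critical point is non-degenerate, because any motion of a trivalent vertex is transverse to one of its edges. So it is the only critical point, and $X(\bL)$ determines $\bL$.
\end{proof}

In the coordinates just chosen the turns are the maps $\xi\mapsto x_e\phi_m(\xi)$, where
$$
\phi_m=-1/h_m .
$$
We let them act on a small disk $|\xi|<r_0$ independent of $\bL$, and use the orthogonal basis of monomials $\xi^j$, indexed by $(a,j)\in\cA\times\NN_0$. Then
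\begin{equation}\label{matrix}
\mathcal L_s=W(s)\,\mathsf J\,\diag\big(e^{-(s+j)L_e}\big),
\end{equation}
where $e$ is the edge of the port $a$ and $\mathsf J$ is the permutation $(a,j)\mapsto(\bar a,j)$. The matrix $W(s)$ does not depend on $\bL$ and has one block for each vertex. At a vertex of degree one the block is
\begin{equation}\label{W}
W_{ij}(s)=[\xi^i]\sum_m\phi_m'(\xi)^s\phi_m(\xi)^j .
\end{equation}
At a trivalent vertex, with the ports suitably numbered modulo $3$, the $m$-th summand of \eqref{W} stands in position $(l,l+m)$. At a cusp we get
$$
W_{ij}(s)=\big(1+(-1)^{i+j}\big)\binom{2s+i+j-1}{i}\zeta(2s+i+j).
$$
For $\Gamma_w$ the graph consists of one cusp and one folded edge, $x_e=w^{-2}$, and \eqref{matrix} is the matrix of \cite{So} up to diagonal conjugation.

Cauchy's estimates and the standard bounds for $\zeta$ show that the entries of $W(s)$ satisfy
\begin{equation}\label{entries}
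|W_{(a,i),(a',j)}(s)|\le\Theta(s)\,C^{i+j},
\end{equation}
where
$$
\Theta(s)=e^{C|s|}\quad\text{if }\re(s)\ge1,\qquad
\Theta(s)=\frac{e^{C(1+|s|)\log(2+|s|)}}{\min(1,\dist(s,\cP))}\quad\text{otherwise}.
$$
By \eqref{det} and \eqref{matrix}, $Z_{X(\bL)}(s)$ extends meromorphically to $\CC\times H^d$, where $H=\{\re(L)>L_0\}$ and $L_0$ is a large constant. Its poles lie in $\cP\times H^d$. For each $\bL\in H^d$ it tends to $1$ as $s\to+\infty$.

\section{The determinant for long edges}\label{sec3}

\subsection{Expansion in principal minors}
Fix $b\in[0,1]^d$ and take $L_e=L+b_e$ with $L\in H$. We write $Z(s,L)$ for the resulting zeta function. The matrix
$$
B(s)=W(s)\,\mathsf J\,\diag\big(e^{-(s+j)b_e}\big)
$$
also satisfies \eqref{entries}, after increasing $C$. For a finite set $I\subset\cA\times\NN_0$ let $B_I$ be the corresponding principal submatrix, and put $\|I\|=\sum_{(a,j)\in I}j$. Then
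\begin{equation}\label{hadamard}
|\det B_I(s)|\le\big(|I|\,\Theta(s)\big)^{|I|}C^{2\|I\|},\qquad |I|\le C\big(1+\|I\|^{1/2}\big).
\end{equation}
Hence the series
\begin{equation}\label{F}
F(s,x,z)=\sum_I(-z)^{|I|}x^{\|I\|}\det B_I(s)
\end{equation}
is holomorphic for $s\notin\cP$, $z\in\CC$ and $|x|<x_0$, where $x_0>0$ is a constant. At a point of $\cP$ the residue of $W$ has finite rank, so $F$ has a pole of bounded order there. The Fredholm expansion reads
$$
Z(s,L)=F(s,e^{-L},e^{-sL}),\qquad \partial_LZ=-\cV F,\qquad \cV=x\partial_x+sz\partial_z .
$$
From \eqref{hadamard} we also get
\begin{equation}\label{smallz}
F(s,x,z)\ne0\qquad\text{if }|z|\,\Theta(s)\le c .
\end{equation}

For $k\ge0$ let $I_k=\cA\times\{0,\dots,k-1\}$ and
$$
\epsilon_k(I)=\sum_{(a,j)\in I\triangle I_k}|j-k|=\|I\|-k|I|+\tfrac12Nk(k+1).
$$
In terms of the variable $t=zx^k$ we have
\begin{equation}\label{level}
x^{Nk(k+1)/2}F=\sum_I(-t)^{|I|}x^{\epsilon_k(I)}\det B_I(s).
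\end{equation}
Since $\epsilon_k(I)=0$ exactly when $I_k\subset I\subset I_{k+1}$, the leading part of \eqref{level} as $x\to0$ is $(-t)^{Nk}P_k(s,t)$, where
$$
P_k(s,t)=\sum_{I_k\subset I\subset I_{k+1}}(-t)^{|I|-Nk}\det B_I(s).
$$
We regard $P_k$ and $t\partial_tP_k$ as polynomials in $t$ of formal degree $N$ and define their resultant
$$
\Delta_k(s)=\Res_t\big(P_k,\,t\partial_tP_k\big).
$$
It is non-zero exactly when $P_k(s,\cdot)$ has $N$ distinct non-zero roots. Our next goal is a lower bound for $\Delta_k(1)$.

\subsection{The vertex matrices}
For a vertex and a number $\chi$, let $W^\chi$ be the matrix obtained by inserting $\chi^m$ into the sum \eqref{W}. We allow $\chi=1$ at vertices of degree one and $\chi^3=1$ at trivalent vertices. The block of a trivalent vertex is conjugate to the direct sum of its three matrices $W^\chi$, by the Fourier transform on the ports. Put
$$
M_k^\chi=\det\big(W^\chi_{ij}(1)\big)_{0\le i,j<k}.
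$$

\begin{lemma}\label{minors}
We have $M_k^\chi=M_k^{\bar\chi}$ and $e^{-Ck^3}\le|M_k^\chi|\le e^{Ck^3}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{entries}. For the rest we use the generating function
$$
\sum_{i,j}(j+1)W_{ij}^\chi(1)\,\xi^i(-\eta)^j=\sum_m\frac{\chi^m\phi_m'(\xi)}{(1+\eta\phi_m(\xi))^2}.
$$
At a cusp the right-hand side is $K(\xi-\eta)$, where $K(\theta)=\sum_{m\ne0}(m+\theta)^{-2}$. At the other vertices, the substitution $\xi=\tan\theta$, $\eta=\tan\theta'$ turns it into
$$
\cos^2\theta\,\cos^2\theta'\,K(\theta-\theta'),\qquad K(\theta)=\sum_m\frac{\chi^m}{\sin^2(\alpha_m+\theta)} .
$$
This substitution and the cosine factors multiply the matrix of Taylor coefficients by unipotent triangular matrices, which do not change the leading principal minors. In all cases, therefore,
$$
M_k^\chi=\prod_{j<k}\frac1{j!\,(j+1)!}\cdot\det\big(K^{(i+j)}(0)\big)_{0\le i,j<k}.
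$$
Moreover $K(\theta)=\int_\RR e^{\theta u}\kappa(u)\,du$ for small $\theta$, with
$$
\kappa(u)=\frac{|u|}{e^{|u|}-1}\qquad\text{or}\qquad\kappa(u)=\frac{u}{2\sinh(\pi u/2)}\sum_m\chi^me^{(\alpha_m-\pi/2)u},
$$
respectively. So the last determinant is the Hankel determinant of the moments of $\kappa$. Replacing $\chi$ by $\bar\chi$ replaces $\kappa(u)$ by $\kappa(-u)$, which leaves it unchanged.

If $\chi=1$, then $\kappa>0$. If $\chi=e^{\pm2\pi i/3}$, then
$$
-\re\kappa(u)=\frac{u\cosh(\pi u/6)}{2\sinh(\pi u/2)}>0 .
$$
For real symmetric matrices $A_1,A_2$ with $A_1$ definite we have $|\det(A_1+iA_2)|\ge|\det A_1|$. Hence the modulus of the Hankel determinant is at least $c^k$ times the Hankel determinant of Lebesgue measure on $[-1,1]$. The latter is the product of the squared norms of the first $k$ monic Legendre polynomials, and is at least $e^{-Ck^2}$.
\end{proof}

\subsection{The polynomial of the graph}
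Let $\mathbf c$ be a tuple of non-zero complex numbers, consisting of a number $c_v$ for each vertex $v$ of degree one and two further numbers $c',c''$. Let $V(\mathbf c)$ be the $N\times N$ block diagonal matrix with the entry $c_v$ at $v$, and with the symmetric circulant block with eigenvalues $c',c'',c''$ at every trivalent vertex. With one variable $Y_e$ for each edge, set
$$
Q(\mathbf c;Y)=\det\big(1-V(\mathbf c)\,\mathsf J\,\diag(Y_e)\big),\qquad
\mathcal D(\mathbf c;Y)=\Res_t\big(Q(\mathbf c;tY),\,t\partial_tQ(\mathbf c;tY)\big).
$$
Here $\mathsf J$ acts on $\CC^{\cA}$ by $a\mapsto\bar a$.

\begin{lemma}\label{graph}
For every such $\mathbf c$, the polynomial $\mathcal D(\mathbf c;\cdot)$ is not zero.
\end{lemma}

\begin{proof}
We first show that $Q=Q(\mathbf c;\cdot)$ is squarefree. It has degree one in $Y_e$ if $e$ is folded, and degree two otherwise. If $Q$ had a repeated factor involving $Y_e$, then $e$ would have two ports $a\ne\bar a$, and the discriminant of $Q$ with respect to $Y_e$ would vanish identically. Setting the other variables to zero leaves
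$$
(1-V_{a\bar a}Y_e)^2-V_{aa}V_{\bar a\bar a}Y_e^2,
$$
whose discriminant is $4V_{aa}V_{\bar a\bar a}$. So $V_{aa}V_{\bar a\bar a}=0$. Up to a monomial factor, $Q$ is also the polynomial of the same form in the variables $Y_e^{-1}$ with $V^{-1}$ in place of $V$. Thus $(V^{-1})_{aa}(V^{-1})_{\bar a\bar a}=0$ as well. The diagonal entries of $V^{\pm1}$ at vertices of degree one are non-zero. At trivalent vertices they equal $(c'+2c'')/3$ and $(c''+2c')/(3c'c'')$, which cannot both vanish. This is a contradiction.

The substitution $Y\mapsto tY$ is an automorphism of $\CC[t,t^{-1},Y]$, so $Q(tY)$ is squarefree in that ring. It has constant term $1$ and degree $N$ in $t$. Therefore it has $N$ distinct non-zero roots over an algebraic closure of $\CC(Y)$.
\end{proof}

We call $b\in[0,1]^d$ \emph{admissible} if there is a constant $C$ such that
\begin{equation}\label{admissible}
|\Delta_k(1)|\ge e^{-C(k+1)^3}\qquad\text{for all }k\ge0 .
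\end{equation}

\begin{prop}\label{aeb}
Almost every $b$ is admissible.
\end{prop}

\begin{proof}
The Schur complement of $W_{I_k}(1)$ in $W_{I_{k+1}}(1)$ is $V(\mathbf c_k)$, where the entries of $\mathbf c_k$ are the quotients $M^\chi_{k+1}/M^\chi_k$. The other factors of $B$ preserve the index $j$. So Schur's formula gives
$$
P_k(1,t)=\det B_{I_k}(1)\cdot Q(\mathbf c_k;tY),\qquad Y_e=e^{-(k+1)b_e},
$$
and $\Delta_k(1)=(\det B_{I_k}(1))^{2N}\mathcal D(\mathbf c_k;Y)$. By Lemma \ref{minors}, the moduli of $\det B_{I_k}(1)$ and of the entries of $\mathbf c_k$ lie between $e^{-C(k+1)^3}$ and $e^{C(k+1)^3}$.

The coefficients of $\mathcal D(\mathbf c;\cdot)$ are fixed polynomials in $\mathbf c$. By Lemma \ref{graph} they have no common zero with non-zero entries. By the Nullstellensatz they generate the unit ideal in the ring of Laurent polynomials. Hence the largest modulus $\mu_k$ of a coefficient of $\mathcal D(\mathbf c_k;\cdot)$ is at least $e^{-C(k+1)^3}$.

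The degree of $\mathcal D$ does not depend on $k$. By the Remez inequality \cite{BG}, the set of $Y\in[0,1]^d$ with $|\mathcal D(\mathbf c_k;Y)|\le\varepsilon\mu_k$ has measure at most $C\varepsilon^c$. The corresponding set of $b$ has measure at most $Ce^{d(k+1)}\varepsilon^c$. Take $\varepsilon=e^{-(k+1)^2}$ and apply the Borel--Cantelli lemma. The finitely many remaining $\Delta_k(1)$ are non-zero for almost every $b$.
\end{proof}

\subsection{A barrier for multiple zeros}
From now on $b$ is admissible.

\begin{lemma}\label{local}
There is a constant $C_1$ with the following property. Let $k\ge0$, $A\ge k+2$ and $s\notin\cP$ satisfy
$$
\Theta(s)\le e^A,\qquad|\Delta_k(s)|\ge e^{-A},\qquad|s+k|\ge e^{-A}.
$$
Suppose that $0<|x|\le e^{-C_1A^2}$ and $|x|^{1/2}\le|zx^k|\le|x|^{-1/2}$, where the lower bound may be omitted if $k=0$. Then $F$ and $\cV F$ do not both vanish at $(s,x,z)$.
\end{lemma}

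\begin{proof}
Put $t=zx^k$. Dividing \eqref{level} by $(-t)^{Nk}$ gives $P_k+\cR$, where $\cR$ is the sum over the sets $I$ with $\epsilon=\epsilon_k(I)\ge1$. For each $\epsilon\geq 0$ there are at most $C^{1+\epsilon}$ sets $I$ with $\epsilon_k(I)=\epsilon$, and they satisfy
$$
|I|\le N(k+1)+C\sqrt\epsilon,\qquad\|I\|\le N(k+1)^2+(k+1)\epsilon .
$$
So \eqref{hadamard} gives $|\det B_I|\le e^{CA^2(1+\epsilon)}$.

An element $(a,j)\in I\triangle I_k$ with $j\ne k$ contributes to $|t^{|I|-Nk}x^\epsilon|$ the factor $|t|^{\pm1}|x|^{|j-k|}\le|x|^{|j-k|/2}$. The elements with $j=k$ together contribute at most $T=\max(1,|t|)^N$. Applying $x\partial_x$ or $t\partial_t$ multiplies the term by $O(1+\epsilon)$. For $C_1$ large it follows that
\begin{equation}\label{rem}
|\cR|+|x\partial_x\cR|+|t\partial_t\cR|\le e^{CA^2}|x|^{1/2}\,T .
\end{equation}
On the other hand, the coefficients of $P_k$ are at most $e^{CA^2}$. The B\'ezout identities which express $\Delta_k$ and $t^{2N-1}\Delta_k$ in terms of $P_k$ and $t\partial_tP_k$ give
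\begin{equation}\label{bez}
|P_k|+|t\partial_tP_k|\ge e^{-CA^2}\,T .
\end{equation}
In the coordinates $(x,t)$ we have $\cV=x\partial_x+(s+k)t\partial_t$. If $F=\cV F=0$, then
$$
P_k=-\cR,\qquad t\partial_tP_k=-t\partial_t\cR-(s+k)^{-1}x\partial_x\cR .
$$
For $C_1$ large this contradicts \eqref{rem} and \eqref{bez}.
\end{proof}

\begin{prop}\label{barrier}
For every sufficiently large $R$ there is $r\in(R,2R)$ such that the circle $|s|=r$ avoids $\cP$, and $Z$ and $\partial_LZ$ have no common zero with $|s|=r$ and real $L\ge R^9$.
\end{prop}

\begin{proof}
Let $\Pi(s)=\prod_{0\le m\le7R}(2s+m-1)$ and $\nu=\lceil2N^2(3R+1)\rceil$. For $k\le3R$ the function $\Pi^\nu\Delta_k$ is entire, and by \eqref{entries} and the maximum principle it is at most $e^{CR^3}$ in modulus on $|s|\le20R$. Together with \eqref{admissible}, this shows that
$$
f=\Pi\cdot\prod_{0\le k\le3R}\Pi^\nu\Delta_k
$$
satisfies $|f|\le e^{CR^4}$ on $|s|\le20R$ and $|f(1)|\ge e^{-CR^4}$.

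We use Cartan's minimum modulus theorem \cite[Lecture 11]{Le}. It states that if $g$ is holomorphic on $|u|\le2e\rho$ with $g(0)=1$ and $|g|\le M$, then $|g|\ge M^{-C(\eta)}$ on $|u|\le\rho$, outside disks whose radii sum to at most $\eta\rho$. Applied around $s=1$ with $\rho=3R$, it gives $r\in(R,2R)$ such that $|f|\ge e^{-CR^4}$ on $|s|=r$. On this circle each factor of $f$ is then bounded below by $e^{-CR^4}$, and hence so are each $\Delta_k$ and each linear factor of $\Pi$.

Thus the hypotheses on $s$ in Lemma \ref{local} hold on the circle for all $k\le3R$, with $A=CR^4$. Given $s$ on the circle, let $k$ be a non-negative integer nearest to $-\re(s)$. Then $x=e^{-L}$ and $z=e^{-sL}$ satisfy the remaining hypotheses as soon as $L\ge CR^8$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

\subsection{Following a resonance}
The next proposition replaces the derivative estimates of the self-adjoint theory.

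\begin{prop}\label{follow}
Let $\cC\subset\CC\times H$ be a closed analytic curve with discrete fibres over $H$, such that $Z=0$ at all points of $\cC$ with $s\notin\cP$. Suppose that $\cC$ has non-empty fibres over arbitrarily large real $L$. Then for every $\eta>0$ there are points $(s,L)\in\cC$ with $L$ real and arbitrarily large and with $|s|\le L^\eta$.
\end{prop}

\begin{proof}
We begin with a zero-free region. Fix $\beta\in(0,\pi/2)$ and a small $\varepsilon>0$. Let $|\arg L|\le\beta$ and $s=1+v$, where $v=0$ or $|\arg(vL)|\le\pi/2-\varepsilon$. Then $\re(sL)\ge c|s||L|$, and $s$ has distance at least $c$ from $(-\infty,\frac12]$. By \eqref{smallz} and the definition of $\Theta$, there is $c_0=c_0(\beta,\varepsilon)>0$ such that, for large $|L|$,
\begin{equation}\label{free}
Z(1+v,L)\ne0\qquad\text{if, in addition, }\re(v)\ge0\ \text{ or }\ |v|\le e^{c_0|L|}.
\end{equation}
The last restriction is caused by the growth of $\zeta$ in the left half-plane. Because of it we apply Harnack's inequality twice.

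\emph{First step.} Let $L_*$ be large and consider the sector $|\arg(L-L_*)|<\pi/8$. By \eqref{free}, the points of $\cC$ over this sector have $s\ne1$ and $|\arg(1-s)|<3\pi/4$. So $\psi=\re(1-s)^{1/2}$ is comparable to $|1-s|^{1/2}$ on them. By Lemma \ref{fibre}, $\psi_*$ is positive and superharmonic, and by hypothesis it is finite at some real point. Lemma \ref{harnack} now gives arbitrarily large real $L_1$ for which $\cC$ contains a point $(s,L_1)$ with $|s|\le CL_1^8$.

\emph{Second step.} Take $\beta$ close to $\pi/2$ and $\varepsilon$ small. Consider the sector $|\arg(L-L_1/2)|<\beta$ and the disk $|s-1|<S$, where $S=e^{c_0L_1/2}$. By \eqref{free}, the points of $\cC$ in the product of these two sets satisfy
$$
s\ne1,\qquad|\arg((1-s)L)|<\pi/2+\varepsilon .
$$
Put $p=\pi/(\pi+4\varepsilon)$ and $\psi=\re\big((1-s)L\big)^p$. On these points
$$
c_1|(1-s)L|^p\le\psi\le|(1-s)L|^p,
$$
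with $c_1>0$ depending only on $\varepsilon$. Let $M=c_1(S/2)^p$. Since $\psi\le M$ forces $|s-1|\le S/2$, Lemma \ref{fibre} shows that $u=\min(M,\psi_*)$ is positive and superharmonic on the sector. By the first step, $u(L_1)\le CL_1^9$.

Fix a large number $\kappa$ and apply Lemma \ref{harnack} with $\Lambda=L_1^\kappa$. We get a real $L_2\in[\Lambda,3\Lambda]$ with
$$
u(L_2)\le C\Lambda^{\pi/2\beta+9/\kappa}.
$$
For large $L_1$ this is smaller than $M$, which grows exponentially in $L_1$. Hence there is a point $(s,L_2)\in\cC$ with
$$
|1-s|\le C\Lambda^{(\pi/2\beta+9/\kappa)/p-1}.
$$
The exponent is smaller than $\eta$ if $\beta$, $\varepsilon$ and $\kappa$ are suitably chosen.
\end{proof}

\subsection{Multiple zeros that remain bounded}
Proposition \ref{barrier} leaves open the possibility that a multiple zero converges to a zero of some $\Delta_k$. We exclude this without any information on those zeros.

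\begin{lemma}\label{discrete}
For all but countably many $s$, the set
$$
\{(x,z):0<|x|<x_0,\ F(s,x,z)=\cV F(s,x,z)=0\}
$$
contains no analytic curve.
\end{lemma}

\begin{proof}
By \eqref{admissible} no $\Delta_k$ vanishes identically. So we may assume that $s\notin\cP$ and that $\Delta_k(s)\ne0$ for all $k$. Suppose that the union $\cC$ of the one-dimensional components is not empty. By \eqref{smallz} its fibres over the punctured $x$-disk are discrete, and $|z|$ is bounded below on it.

By Lemma \ref{fibre}, the infimum of $\log|z|$ over the fibres is a superharmonic function of $x$. Its means over the circles $|x|=\rho$ are finite and concave in $\log\rho$, so they are $O(\log(1/\rho))$ as $\rho\to0$. Thus there is an integer $K$ such that $\cC$ contains points with $x\to0$ and $|z|\le|x|^{-K}$. Each of them lies in the range of Lemma \ref{local} for some $k\le K$, with $A$ depending only on $s$ and $K$. This is a contradiction.
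\end{proof}

\begin{lemma}\label{puiseux}
Let $K\in\NN$. Consider a curve
$$
\tau\longmapsto(s,x,t)=\big(s(\tau),\tau^n,\tau^mg(\tau)\big),
$$
where $m,n\ge1$, the functions $s$ and $g$ are holomorphic in a disk around $0$, and $g$ has no zeros. If uncountably many of its points satisfy $x>0$ and $t=x^{s+K}$, then $s$ is a rational constant.
\end{lemma}

\begin{proof}
After rotating $\tau$ by an $n$-th root of unity, we may assume that uncountably many of these points have $\tau>0$. By analyticity,
$$
\big(n(s(\tau)+K)-m\big)\log\tau=\log g(\tau)
$$
for all small $\tau>0$, for some holomorphic branch of $\log g$. Continuing around $\tau=0$ gives $n(s(\tau)+K)\equiv m$.
\end{proof}

\begin{prop}\label{bounded}
\leavevmode
\begin{enumerate}
\item[(i)] If $s_0\notin\QQ$, then $Z(s_0,L)$ does not vanish for all large real $L$.
\item[(ii)] For every $r>0$ there is $L_r$ such that, for all but countably many real $L>L_r$, the functions $Z(\cdot,L)$ and $\partial_LZ(\cdot,L)$ have no common zero with $|s|\le r$ and $s\notin\QQ$.
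\end{enumerate}
\end{prop}

\begin{proof}
Fix an integer $K>r+1$, where in part (i) we take $r=|s_0|$. Let $\widetilde F(s,x,t)$ be the series \eqref{level} with $k=K$. It is holomorphic near $x=t=0$, apart from poles of bounded order at $s\in\cP$. For $s\notin\cP$ the function $\widetilde F(s,\cdot,\cdot)$ is not identically zero, because $F(s,x,0)=1$. A zero $(s,L)$ of $Z$ with $|s|\le r$ and $L$ real gives a zero of $\widetilde F$ with $x=e^{-L}$ and $t=x^{s+K}$. Both $x$ and $t$ tend to $0$ as $L\to\infty$, uniformly in $s$.

For (i), the zero set of $\widetilde F(s_0,\cdot,\cdot)$ near the origin is a finite union of curves. Those not contained in $\{xt=0\}$ have Puiseux parametrizations as in Lemma \ref{puiseux}. By that lemma, each of them accounts for only countably many $L$.

For (ii), fix $s_0$ with $|s_0|\le r$. Consider the germ at $(s_0,0,0)$ of the set $\widetilde F=\cV\widetilde F=0$, after multiplying $\widetilde F$ by a power of $s-s_0$ if $s_0\in\cP$. Let $S$ be a two-dimensional component which is not contained in $\{xt=0\}$. If $s$ were not constant on $S$, then uncountably many slices of $S$ with fixed $s$ would contain curves in $\{xt\ne0\}$, against Lemma \ref{discrete}. So $S$ is the plane $s=s_0$. This is possible only if $s_0\in\cP\subset\QQ$.

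It follows that near $(s_0,0,0)$ all solutions with $xt\ne0$ and $s\notin\QQ$ lie on finitely many curves. By Lemma \ref{puiseux}, these account for only countably many $L$. Finitely many such neighbourhoods cover the compact set $\{|s|\le r\}\times\{(0,0)\}$, and (ii) follows.
\end{proof}

\subsection{Finishing the proof}
The set $\cE$ is discrete, since it is contained in the union of $\cP$ and the zero set of a single function $Z_X$. Its elements are rational by Proposition \ref{bounded}(i), applied to any admissible $b$. This proves part (i) of Theorem \ref{main}.

We turn to part (ii). Let $U$ be a neighbourhood as in Lemma \ref{extension}. Denote by $\cM_U\subset\CC\times U$ the union of those irreducible components of the zero divisor of $Z$ which have multiplicity at least two and are not of the form $\{s=\mathrm{const}\}$. The extensions of $Z$ are unique near real points, so these hypersurfaces agree there on overlaps. We claim that every $\cM_U$ is empty.

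Suppose that $\cM_U\ne\emptyset$ for some $U$. By Lemma \ref{fibre}, the infimum of $\log|s-s_*|$ over the fibres of $\cM_U$ is plurisuperharmonic on $U$. So the fibres are non-empty outside a pluripolar set, and a pluripolar set meets the real points of $U$ in a null set. Then $\cM_{U'}\ne\emptyset$ for every $U'$ whose real part meets that of $U$. Since $\cT$ is connected, the fibre over almost every $X\in\cT$ is non-empty. For a fixed $s_0$, the points whose fibre contains $s_0$ form a proper analytic subset. Hence
\begin{equation}\label{ae}
\text{for almost every $X$, the fibre over $X$ is non-empty and disjoint from $\QQ$.}
\end{equation}

Define $\cM\subset\CC\times H^d$ in the same way, using the extension of Section \ref{long}. By Lemma \ref{dominant}, property \eqref{ae} holds for $\cM$ and almost every real $\bL\in H^d$. By Fubini's theorem and Proposition \ref{aeb}, we can choose an admissible $b$ such that the curve
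$$
\cC=\{(s,L)\in\CC\times H:(s,(L+b_e)_e)\in\cM\}
$$
has non-empty fibres, disjoint from $\QQ$, over almost every real $L\in H$. At all points of $\cC$ with $s\notin\cP$ we have $Z=\partial_LZ=0$.

Proposition \ref{follow} gives a point $(s,L_2)\in\cC$ with $L_2$ real, as large as we please, and $|s|\le L_2^{1/10}$. Apply Proposition \ref{barrier} with $R=L_2^{1/9}$. It provides $r>R$ such that $\cC$ has no point with $|s|=r$ over any real $L\ge L_2$. By the argument principle, the number of points of $\cC$ with $|s|<r$, counted with multiplicity, is constant for real $L\ge L_2$. It is positive at $L_2$. So for almost every real $L\ge L_2$, the functions $Z$ and $\partial_LZ$ have a common zero with $|s|<r$ and $s\notin\QQ$. This contradicts Proposition \ref{bounded}(ii), and the claim is proved.

Now let $X_0\in\cT$ and let $s_0\notin\cE$ be a zero of $Z_{X_0}$. The divisor of $Z$ has no component $\{s=s_0\}$, since otherwise analytic continuation over $\cT$ would give $s_0\in\cE$. By the claim, the germ of $Z$ at $(s_0,X_0)$ is therefore squarefree. So the discriminant of its Weierstrass polynomial in $s$ is a non-zero holomorphic function near $X_0$, and its restriction to $\cT$ is non-zero as well. Outside the zero set of this discriminant, the zeros of $Z_X$ near $s_0$ are simple.

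Countably many such neighbourhoods cover the zeros of $Z$ in $(\CC\smallsetminus\cE)\times\cT$. Let $\mathcal N$ be the union of the real zero sets of the corresponding discriminants. It is meagre and has measure zero, and it is countable if $\dim\cT=1$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
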